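\documentclass[a4paper,leqno,12pt]{amsart}
\usepackage{amssymb}
\usepackage{fullpage}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\PP}{\mathbf{P}}
\newcommand{\QQ}{\mathbf{Q}}
\newcommand{\EE}{\mathbf{E}}
\newcommand{\TT}{\mathcal{T}}
\newcommand{\hT}{\widehat{\mathcal{T}}}
\newcommand{\UU}{\mathcal{U}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\eps}{\varepsilon}

\newtheorem{theo}{Theorem}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\title[Poisson boundary of discrete actions]{Poisson boundary of discrete actions on $\R$-trees, circles and hyperbolic spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We identify the Poisson boundary of every non-degenerate random walk of finite entropy on a countable group with a discrete non-elementary action on an $\R$-tree, on the circle, on the boundary of a Gromov hyperbolic space, or on a finite product of such spaces. The actions on trees and on the circle are by arbitrary homeomorphisms, the spaces need not be proper, and no moment condition is imposed. For actions which are not discrete, we give a necessary and sufficient condition for the natural boundary to be maximal. The proofs rest on a new maximality criterion, obtained by comparing two sample paths conditioned to have the same limit.
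\end{abstract}

\maketitle

\section*{Introduction}

Let $\mu$ be a probability measure on a countable group $G$, and let $x_n=g_1\cdots g_n$ be the random walk with independent increments of law $\mu$. A $G$-space $Z$ with a $\mu$-stationary probability measure $\lambda$ turns each $F\in L^\infty(Z,\lambda)$ into a bounded $\mu$-harmonic function $g\mapsto\int F\,d(g\lambda)$. It is the \emph{Poisson boundary} of $(G,\mu)$ when this map is an isometry onto the space of all bounded harmonic functions. Geometry often supplies an equivariant quotient of the Poisson boundary, called a \emph{$\mu$-boundary}. The difficulty is to decide whether this quotient is \emph{maximal}, that is, equal to the Poisson boundary. The measure $\mu$ is \emph{non-degenerate} if its support generates $G$ as a semigroup, and its \emph{entropy} is $H(\mu)=-\sum\mu(g)\log\mu(g)$.

\medskip

Gautero and Math\'eus \cite{GM} studied extensions of free and surface groups through their actions by homotheties on $\R$-trees. Their proofs of maximality use the geometry of each particular group and a moment condition on $\mu$, and they expected other groups to be accessible. We show that the action alone is enough, and that it need not respect the metric at all.

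For a separable $\R$-tree $\TT$, let $\hT$ be the union of its completion and its Gromov boundary, with the observers' topology. This is a compact space, to which isometries and homotheties of $\TT$ extend. An action of $G$ on $\hT$ by homeomorphisms has \emph{type $(T)$} if it has no finite orbit and no proper closed invariant subtree.

\begin{theo}\label{tree}
Let a countable group $G$ have an action of type $(T)$ on $\hT$, such that some finite set of branch points has a finite pointwise stabilizer. Let $\mu$ be a non-degenerate probability measure on $G$ with finite entropy. Then $\hT$, with its unique $\mu$-stationary probability measure, is the Poisson boundary of $(G,\mu)$.
\end{theo}

The hypothesis on stabilizers is a form of discreteness, and it has a counterpart on the circle. An action on the circle by homeomorphisms has \emph{type $(S)$} if every orbit is dense and every proper closed arc has arbitrarily short images.

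\begin{theo}\label{circle}
Let $G$ be a subgroup of $\mathrm{Homeo}(\mathbb S^1)$ of type $(S)$ which is discrete for the uniform topology. Let $\mu$ be a non-degenerate probability measure on $G$ with finite entropy. Then the circle, with its unique $\mu$-stationary probability measure, is the Poisson boundary of $(G,\mu)$.
\end{theo}

Suppose next that $G$ acts by isometries on a separable geodesic Gromov hyperbolic space $X$, with two loxodromic elements having no common fixed point in $\partial X$. We say that its action on the limit set $\Lambda\subset\partial X$ has \emph{type $(H)$}.

In each of the three types, a non-degenerate $\mu$ has a unique stationary measure, which is the law of a random limit point of the walk. We write $f_n\to1$, for a sequence in $G$, when
\begin{itemize}
\item in type $(T)$, each branch point is fixed by $f_n$ for all large $n$;
\item in type $(S)$, $f_n$ tends uniformly to the identity;
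\item in type $(H)$, $f_n$ tends pointwise to the identity on $\Lambda$.
\end{itemize}
If $G$ acts on several spaces, $f_n\to1$ means that this holds in each of them. The action is \emph{discrete} if no sequence of distinct elements tends to $1$. Both theorems above are special cases of the following one.

\begin{theo}\label{main}
Let a countable group $G$ act on spaces $Z_1,\dots,Z_s$, each action being of type $(T)$, $(S)$ or $(H)$. Let $\mu$ be a non-degenerate probability measure on $G$ with finite entropy, and let $\lambda$ be the joint law of the limit points on $Z=Z_1\times\dots\times Z_s$. If the action is discrete, then $(Z,\lambda)$ is the Poisson boundary of $(G,\mu)$.
\end{theo}

The actions on the individual factors need not be discrete. For example, the theorem applies to every proper action on a finite product of hyperbolic spaces which has type $(H)$ on each factor.

Without discreteness, maximality fails exactly when the walk has exponentially many more near-coincidences than coincidences. Call $\Phi\subset G$ a \emph{neighbourhood of the identity} if every sequence tending to $1$ eventually lies in $\Phi$. Call a set $\Phi\ni1$ \emph{$\mu$-thin} if
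\[
\frac1n\log\frac{\mu^{*n}(x_n\Phi)}{\mu^{*n}(x_n)}\longrightarrow0\qquad\text{in probability.}
\]
Finite sets are $\mu$-thin, since the ratio is at least $1$ and has expectation at most $|\Phi|$.

\begin{theo}\label{iff}
Keep the assumptions of Theorem \ref{main}, except discreteness. Then $(Z,\lambda)$ is the Poisson boundary of $(G,\mu)$ if and only if some neighbourhood of the identity is $\mu$-thin.
\end{theo}

Let us compare these statements with earlier work. For isometric actions on one hyperbolic space, maximality was proved under finite entropy and finite logarithmic moment by Kaimanovich \cite{K} for hyperbolic groups and discontinuous actions, and by Maher and Tiozzo \cite{MT,MT2} for acylindrical actions and actions with a WPD element. All these proofs use Kaimanovich's strip criterion. Chawla, Forghani, Frisch and Tiozzo \cite{CFFT} removed the moment condition for actions with a WPD element, by recording distances between pivotal times. Such actions are discrete, so Theorem \ref{main} contains their result, with a different proof. It also applies, already for one tree, to groups which are not acylindrically hyperbolic (Section \ref{exotic}). For discrete groups of matrices and for nonpositively curved spaces, under a first moment condition, see Ledrappier \cite{L} and Karlsson--Margulis \cite{KM}.

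Much less was known for actions which are not isometric. Besides \cite{GM}, Malyutin, Nagnibeda and Serbin \cite{MNS} treated free actions on $\Z^n$-trees. Proximality and boundary maps for general actions on dendrites were studied by Malyutin \cite{M} and Duchesne--Monod \cite{DM}. On the circle, Deroin \cite{D} proved maximality for $C^1$-locally discrete groups of diffeomorphisms, under regularity and moment assumptions; see also \cite{HJX}. Theorem \ref{circle} needs neither of these assumptions. It does not contain Deroin's theorem, whose notion of discreteness is weaker. As far as we know, Theorems \ref{tree} and \ref{circle} are new even for finitely supported measures.

Neither finite entropy nor discreteness can simply be dropped. Chawla and Frisch \cite{CF} found a measure of infinite entropy on a free group for which the Gromov boundary is not maximal. Gilabert Vio, Kravaris and Silva \cite{GKS} showed that the circle is not maximal for finite entropy walks on Thompson's group $T$.

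\medskip

Section \ref{method} states the general criterion and explains the idea. Section \ref{walks} contains the material on entropy, and the criterion is proved in Section \ref{two}. Its hypotheses are checked for trees and the circle in Section \ref{trees}, and for hyperbolic spaces and convergence groups in Section \ref{hyp}. The four theorems are deduced in Section \ref{proofs}. Section \ref{examples} gives examples.

\section{The method}\label{method}

Throughout, a \emph{$G$-space} is a complete separable metric space $(Z,d)$ on which the countable group $G$ acts by homeomorphisms. Our geometric hypothesis involves no metric on $G$.

\begin{definition}
A $G$-space $Z$ satisfies \emph{condition} (CA) if for every compact $K\subset Z$ and every $r>0$ there is a finite set $A\subset Z$ with the following property. For every $\rho>0$ there is a finite set $B\subset Z$ such that, for all $g\in G$ and $z\in K\cap gK$,
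\[
d(z,gB)<r\qquad\text{or}\qquad d(g^{-1}z,g^{-1}A)<\rho .
\]
\end{definition}

The model is the circle. If $J$ is a short arc from $z$ to a point of $A$, then $g^{-1}J$ is either short, or long enough to meet $B$. It is important that $A$ does not depend on $\rho$.

If $\UU$ is a finite family of subsets of $G$-spaces, we set
\[
\Phi(\UU)=\{g\in G\ :\ gU\cap U\neq\emptyset\ \text{ for all }U\in\UU\}.
\]
In the next three statements, $\mu$ may be degenerate. Joins are defined in Section \ref{bdy}.

\begin{theorem}\label{criterion}
Let $\mu$ have finite entropy, and let $(Z_t,\lambda_t)$, $1\le t\le s$, be non-trivial $\mu$-boundaries satisfying {\rm(CA)}. Let $\UU$ be a finite family of sets, each of which is an open subset of positive measure of some $Z_t$. If $\Phi(\UU)$ is $\mu$-thin, and in particular if it is finite, then the join of the $(Z_t,\lambda_t)$ is the Poisson boundary of $(G,\mu)$.
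\end{theorem}

The converse direction of Theorem \ref{iff} comes from the following.

\begin{proposition}\label{converse}
Let $\mu$ have finite entropy, and let $(Z,\lambda)$ be a non-trivial maximal $\mu$-boundary with limit point $\xi$. Let $1\in\Phi\subset G$, and suppose that for some finite set $A\subset Z$,
\begin{equation}\tag{CC}
\sup_{u\in\Phi}\,d(\xi,x_nuA)\longrightarrow0\qquad\text{in probability.}
\end{equation}
Then $\Phi$ is $\mu$-thin.
\end{proposition}

Theorem \ref{criterion} also covers convergence actions, hence Floyd boundaries, Bowditch boundaries and spaces of ends. Azemar \cite{A} obtained the next result for finitely generated groups under a logarithmic moment condition.

\begin{corollary}\label{convergence}
Let $G$ act as a convergence group on a compact metric space $Z$. Let $\mu$ have finite entropy, and assume that the subgroup generated by its support has no finite orbit in $Z$. Then $Z$, with its unique $\mu$-stationary measure, is the Poisson boundary of $(G,\mu)$.
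\end{corollary}

Here is the idea behind Theorem \ref{criterion}. Take two paths $\{x_j\}$ and $\{y_k\}$ which are independent given their common limit. They share an amount $h$ of information per step, where $h$ is the Furstenberg entropy of the boundary. Reveal them in turn, advancing $y$ whenever the known part of $x$ locates the limit accurately as seen from $y_k$. In this way $x$ predicts $y$ at rate almost $h$, which uses up all the shared information. So $y$ can predict almost nothing about $x$.

On the other hand, whenever $x$ advances, condition (CA) says that the limit, seen from $x_j$, is close to the finite set $x_j^{-1}y_kB$. If this set missed a member of $\UU$, then $y$ would predict something about $x$. Hence it usually meets all of them, and this determines $x_j$ from $y_k$ up to finitely many translates of $\Phi(\UU)$.

\section{Random walks, $\mu$-boundaries and entropy}\label{walks}

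The first two subsections recall standard facts, for which we refer to \cite{KV,K}.

\subsection{$\mu$-Boundaries}\label{bdy}

Let $\PP$ be the law of the walk started at $x_0=1$. A pair $(Z,\lambda)$ is a \emph{$\mu$-boundary} if $\lambda$ is the law of a random point $\xi=\xi(g_1,g_2,\dots)$ of the $G$-space $Z$ satisfying $\xi=g_1\,\xi(g_2,g_3,\dots)$ almost surely. We call $\xi$ the \emph{limit point}, and we put
\[
\xi_n=x_n^{-1}\xi=\xi(g_{n+1},g_{n+2},\dots).
\]
The sequence $(g_{n+1},\xi_n)$ is a factor of a Bernoulli shift, so the ergodic theorem applies to it along any arithmetic progression. Given $g_1,\dots,g_n$, the law of $\xi$ is $x_n\lambda$. The boundary is \emph{non-trivial} if $\lambda$ is not a Dirac measure. The \emph{join} of finitely many $\mu$-boundaries is their product, with the joint law of their limit points.

Let $Z$ be a compact $G$-space. It carries a stationary measure $\lambda$. Almost surely $x_n\lambda$ converges weakly to a measure $\lambda_\infty$, whose expectation is $\lambda$. Moreover $x_ng\lambda\to\lambda_\infty$ for every $g$ in the semigroup generated by the support of $\mu$ \cite{GR}. If $\lambda_\infty$ is almost surely a Dirac measure $\delta_\xi$, then $(Z,\lambda)$ is a $\mu$-boundary. If this holds for every stationary measure, then there is only one, as one sees by averaging two of them.

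\subsection{Entropy}

Assume $H(\mu)<\infty$, and let $(Z,\lambda)$ be a $\mu$-boundary. Put
\[
R_n=\frac{d(x_n\lambda)}{d\lambda}(\xi)=\prod_{j=0}^{n-1}\frac{d(g_{j+1}\lambda)}{d\lambda}(\xi_j).
\]
By Bayes' formula, for $a_1,\dots,a_n$ in the support of $\mu$,
\begin{equation}\label{bayes}
\PP(g_1=a_1,\dots,g_n=a_n\mid\xi)=\mu(a_1)\cdots\mu(a_n)\,\frac{d(a_1\cdots a_n\lambda)}{d\lambda}(\xi).
\end{equation}
The variable $\log R_1$ is integrable, and its mean $h(\lambda)\in[0,H(\mu)]$ is the \emph{Furstenberg entropy}. It is positive when the boundary is non-trivial, and it is multiplied by $\ell$ when $\mu$ is replaced by $\mu^{*\ell}$. The ergodic theorem gives
\begin{equation}\label{birkhoff}
\tfrac1n\log R_n\longrightarrow h(\lambda)\qquad\text{almost surely.}
\end{equation}
Let $h(\mu)=\lim H(\mu^{*n})/n$.

\begin{theorem}[\cite{De,KV,K}]\label{KV}
Almost surely $-\frac1n\log\mu^{*n}(x_n)\to h(\mu)$. Moreover $h(\lambda)\le h(\mu)$, with equality if and only if $(Z,\lambda)$ is the Poisson boundary.
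\end{theorem}

\subsection{Predicting a block of increments}

Knowing $\xi$ gives about $Lh(\lambda)$ units of information on $x_L$. The next lemma says that a short list of points, one of which is close to $\xi$, does almost as well.

\begin{lemma}\label{predict}
Let $h=h(\lambda)$, $\eps>0$ and $p\ge1$. For every large integer $L$ there are $\rho>0$ and compact, possibly empty, sets $C_g\subset Z$ $(g\in G)$ such that:
\begin{enumerate}
\item $\PP(\xi\in C_{x_L})>1-\eps$;
\item for every $Y\subset Z$ with at most $p$ points there is a function $\psi_Y\colon G\to[e^{-\eps L},\infty)$ with $\sum_g\mu^{*L}(g)\psi_Y(g)\le1$ and
\[
\psi_Y(g)\ge e^{(h-2\eps)L}\quad\text{whenever}\quad d(Y,C_g)<\rho .
\]
\end{enumerate}
\end{lemma}

\begin{proof}
For $g$ in the support of $\mu^{*L}$, choose a Borel version $F_g$ of $d(g\lambda)/d\lambda$. By stationarity we may assume that $\sum_g\mu^{*L}(g)F_g\le1$ everywhere. Let $D_g=\{F_g\ge e^{(h-\eps)L}\}$. By \eqref{birkhoff}, $\PP(\xi\in D_{x_L})>1-\eps$ for large $L$. Inner regularity gives compact sets $C_g\subset D_g$, all but finitely many of them empty, which satisfy (1).

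By compactness, there is $\rho>0$ such that any subfamily of the $C_g$ whose $\rho$-neighbourhoods have a common point has itself a common point. Evaluating $\sum\mu^{*L}(g)F_g$ at such a point, we get
\[
\mu^{*L}\{g: d(z,C_g)<\rho\}\le e^{-(h-\eps)L}\qquad\text{for every }z\in Z.
\]
As soon as $2p\le e^{\eps L}$, the function
\[
\psi_Y(g)=\frac12+\frac{e^{(h-\eps)L}}{2p}\,\one_{\{d(Y,C_g)<\rho\}}
\]
satisfies (2).
\end{proof}

\section{Two paths with the same limit}\label{two}

\subsection{The main estimate}

Let $H(\mu)<\infty$ and let $(Z,\lambda)$ be a $\mu$-boundary. Choose $\xi$ with law $\lambda$, and then two independent paths $\{x_n\}$ and $\{y_n\}$ with the conditional law of the walk given $\xi$. Let $\QQ$ be the law of this pair. Each of the two paths has law $\PP$ and limit point $\xi$. We keep the notation $g_j,\xi_j,R_j$ for the first path, and we write $\zeta_k=y_k^{-1}\xi$ and $R'_k=\frac{d(y_k\lambda)}{d\lambda}(\xi)$ for the second.

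\begin{proposition}\label{key}
Assume that $(Z,\lambda)$ is non-trivial and satisfies {\rm(CA)}. Let $U_1,\dots,U_q$ be open sets of positive measure, and let $0<\eta<1$. For every large integer $\ell$ there is a finite set $B\subset Z$ such that, $\QQ$-almost surely, the set
\[
\{j\ :\ \text{for some }k\le3j,\ \ x_{\ell j}^{-1}\,y_{\ell k}\,B\ \text{ meets every }U_i\}
\]
has lower density at least $1-\eta$.
\end{proposition}

\begin{proof}
\emph{Step 1: the constants.} Choose points $z_i\in U_i$ in the support of $\lambda$, and $r>0$ such that the open ball of radius $2r$ about $z_i$ lies in $U_i$ for each $i$. Let $V_i$ be the open ball of radius $r$ about $z_i$, and put
\[
c=\tfrac14\min_i\lambda(V_i),\qquad E_i=\{g\in G: g\lambda(V_i)>\tfrac12\}.
\]
By martingale convergence, $x_n\lambda(V_i)\to\one_{V_i}(\xi)$ almost surely. So the symmetric difference of the events $\{x_\ell\in E_i\}$ and $\{\xi\in V_i\}$ has probability tending to $0$ as $\ell\to\infty$. Fix a large $\ell$, and observe both paths only at the multiples of $\ell$. This replaces $\mu$ by $\mu^{*\ell}$. We may therefore assume that $\ell=1$ and that
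\begin{equation}\label{constants}
h:=h(\lambda)\ge1,\qquad \mu(E_i)\ge2c,\qquad \PP\big(\exists i:\ g_1\in E_i,\ \xi\notin V_i\big)<\frac{c\eta}4 .
\end{equation}

We now make the following choices, in this order.
\begin{itemize}
\item Put $\eps=c\eta/(100h)$, and take a compact set $K$ with $\lambda(K)>1-\eps$.
\item Take the finite set $A$ given by (CA) for $K$ and $r$; we may assume it is non-empty.
\item Take $L$ so large that Lemma \ref{predict} holds for $\eps$ and $p=|A|$, and that $\sum_{i\le m/L}\binom mi\le e^{\eps m}$ for all $m\geq 1$. The lemma provides $\rho$, the sets $C_g$ and the functions $\psi_Y$.
\item Take the finite set $B$ given by (CA) for $\rho$.
\end{itemize}
Say that $\gamma\in G$ is \emph{spread} if $\gamma B$ meets every $U_i$. In that case let $\varphi_\gamma$ be the constant function $1$ on $G$. Otherwise let $i$ be the least index with $\gamma B\cap U_i=\emptyset$, and put
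\[
\varphi_\gamma=e^{c}\big(1-\tfrac12\one_{E_i}\big).
\]
In both cases $\sum_g\mu(g)\varphi_\gamma(g)\le1$, because $e^c(1-c)\le1$.

\medskip

\emph{Step 2: an upper bound for all schedules.} A \emph{schedule} is a path in $\mathbb N^2$ which starts at $(0,0)$ and uses the two moves
\[
(j,k)\to(j+1,k)\quad\text{(horizontal)},\qquad (j,k)\to(j,k+L)\quad\text{(vertical)}.
\]
Writing $\gamma=x_j^{-1}y_k$, we give these moves the respective weights
\[
\varphi_\gamma(g_{j+1})\qquad\text{and}\qquad\psi_{\gamma^{-1}A}(y_k^{-1}y_{k+L}).
\]
The weight $W_\sigma$ of a finite schedule $\sigma$ is the product of the weights of its moves.

Fix a non-random schedule $\sigma$ ending at $(j,k)$. Under the product law $\PP\otimes\PP$, the weight of each move has conditional mean at most $1$ given the increments used by the previous moves. Hence $W_\sigma$ has mean at most $1$ under $\PP\otimes\PP$.

By \eqref{bayes}, the joint law of $(g_1,\dots,g_j)$ and the whole path $y$ under $\QQ$ has density $\frac{d(x_j\lambda)}{d\lambda}(\xi)$ with respect to their joint law under $\PP\otimes\PP$, where $\xi$ is the limit point of $y$. Thus $\EE_\QQ[W_\sigma/R_j]\le1$. Symmetrically, $\EE_\QQ[W_\sigma/R'_k]\le1$. By Markov's inequality,
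\[
\QQ\big(W_\sigma>e^{2\eps(j+k)}\min(R_j,R'_k)\big)\le2e^{-2\eps(j+k)}.
\]
By the choice of $L$, at most $e^{\eps m}$ schedules end on the line $j+k=m$. The Borel--Cantelli lemma and \eqref{birkhoff} show that, almost surely, \emph{every} finite schedule $\sigma$, with endpoint $(j,k)$, satisfies
\begin{equation}\label{upper}
\log W_\sigma\le h\min(j,k)+3\eps(j+k)+O(1).
\end{equation}
Here and below, $O(1)$ depends on the two paths but not on $\sigma$, $j$ or $k$.

\medskip

\emph{Step 3: a lower bound for one schedule.} We define an infinite schedule which depends on the two paths. At $(j,k)$, with $\gamma=x_j^{-1}y_k$, move vertically if
\[
\zeta_k\notin K\qquad\text{or}\qquad d(\zeta_k,\gamma^{-1}A)<\rho,
\]
and horizontally otherwise. Note that $\zeta_k=\gamma^{-1}\xi_j$.

Call a multiple $k$ of $L$ \emph{good} if $\zeta_k$ belongs both to $K$ and to $C_g$, where $g=y_k^{-1}y_{k+L}$. This depends only on the path $y$, and the good multiples have asymptotic frequency greater than $1-2\eps$. A vertical move from a good $k$ has $d(\gamma^{-1}A,C_g)<\rho$, so its weight is at least $e^{(h-2\eps)L}$. Any other vertical move has weight at least $e^{-\eps L}$. Since $h\geq 1$, the vertical moves made before reaching $(j,k)$ contribute to the logarithm of the weight at least
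\[
(1-2\eps)(h-2\eps)k-\eps k-O(1)\ \ge\ hk-5h\eps k-O(1).
\]

Call an integer $j$ \emph{bad} if $\xi_j\notin K$, or if $g_{j+1}\in E_i$ and $\xi_j\notin V_i$ for some $i$. This depends only on the path $x$. By \eqref{constants}, the bad integers have asymptotic frequency less than $c\eta/2$.

Consider a horizontal move from $(j,k)$. If $\gamma$ is spread, its weight is $1$. Suppose that $\gamma$ is not spread, and let $i$ be the index which defines $\varphi_\gamma$. The weight is then at least $e^c/2$, and we claim that it equals $e^c$ unless $j$ is bad. Indeed, if $j$ is not bad, both $\xi_j$ and $\gamma^{-1}\xi_j$ lie in $K$, and $d(\gamma^{-1}\xi_j,\gamma^{-1}A)\ge\rho$. Condition (CA) gives $d(\xi_j,\gamma B)<r$. Since $\gamma B$ misses $U_i$, we get $\xi_j\notin V_i$, and therefore $g_{j+1}\notin E_i$. This proves the claim.

Let $n_j$ be the number of moves, among the first $j$ horizontal ones, at which $\gamma$ is not spread. We have shown that the initial part $\sigma$ of our schedule which ends at $(j,k)$ satisfies
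\begin{equation}\label{lower}
\log W_\sigma\ge c\,n_j-\frac{c\eta}2\,j+hk-5h\eps k-O(1).
\end{equation}

\medskip

\emph{Step 4: comparison.} Since $8h\eps\le c\eta/12$, inequalities \eqref{upper} and \eqref{lower} give, at every point $(j,k)$ of the schedule,
\[
c\,n_j+h\big(k-\min(j,k)\big)\le\frac{c\eta}2\,j+\frac{c\eta}{12}\,(j+k)+O(1).
\]
Both terms on the left are non-negative. As $h\ge1$ and $c\eta\le1/4$, the second one yields $k\le2j+O(1)$. In particular $j\to\infty$ along the schedule, and eventually $k\le3j$. The first one then yields $n_j\le\frac34\eta j+O(1)$. The proposition follows.
\end{proof}

\subsection{Proof of Theorem \ref{criterion}}

We confine $x_n$ to a small random set, in the manner of \cite{K,LP}. Let $(Z,\lambda)$ be the join and $\xi=(\xi^1,\dots,\xi^s)$ its limit point. Adding the sets $Z_t$ to $\UU$ does not change $\Phi=\Phi(\UU)$, so we may assume that each factor contains a member of $\UU$.

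For a family of points $\mathbf p=(p_U)_{U\in\UU}$, with $p_U$ in the factor containing $U$, define the \emph{cell}
\[
C(\mathbf p)=\{g\in G: g^{-1}p_U\in U\ \text{ for all }U\in\UU\}.
\]
If $g,g'\in C(\mathbf p)$, then $g^{-1}g'$ maps $g'^{-1}p_U\in U$ to $g^{-1}p_U\in U$. So any cell containing $g$ is contained in $g\Phi$.

Given the path $x$, choose independent paths $y^1,\dots,y^s$, where $y^t$ has the conditional law of the walk given $\xi^t$. Each pair $(x,y^t)$ has the law $\QQ$ associated with $Z_t$. The family $\mathbf y=(y^t)$ is conditionally independent of $x$ given $\xi$.

Apply Proposition \ref{key} in each factor to the members of $\UU$ lying in it, with $\eta=1/(2s)$ and a common $\ell$. Let $B_t$ be the resulting finite sets. For $n=\ell j$, let $\mathcal C_n$ be the collection of cells $C(\mathbf p)$ obtained by choosing integers $k_1,\dots,k_s\le3j$ and then points $p_U\in y^t_{\ell k_t}B_t$ for $U\subset Z_t$. This collection depends only on $\mathbf y$ and has $O(n^s)$ members. Almost surely, $x_{\ell j}$ belongs to a member of $\mathcal C_{\ell j}$ for a set of $j$ of lower density at least $1/2$. By Fatou's lemma, for infinitely many $n$ the point $x_n$ belongs to a member of $\mathcal C_n$ with probability at least $1/3$.

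Fix $\eps>0$ and put
\[
S_n=\bigcup_{C\in\mathcal C_n}\{g\in C:\ \mu^{*n}(g)>e^{-\eps n}\mu^{*n}(C)\}.
\]
This set depends only on $\mathbf y$ and has $O(n^se^{\eps n})$ elements. Since $\Phi$ is $\mu$-thin, $\PP(x_n\in S_n)\ge1/4$ for infinitely many $n$. On the other hand, by \eqref{bayes}, the conditional law of $x_n$ given $\xi$ and $\mathbf y$ gives mass $\mu^{*n}(x_n)R_n$ to the point $x_n$. Therefore
\[
\PP\big(x_n\in S_n,\ \ \mu^{*n}(x_n)R_n\le e^{-2\eps n}\big)=O(n^se^{-\eps n})\longrightarrow0 .
\]
But $-\frac1n\log(\mu^{*n}(x_n)R_n)\to h(\mu)-h(\lambda)$ almost surely. Hence $h(\mu)-h(\lambda)\le2\eps$. As $\eps$ is arbitrary, Theorem \ref{KV} concludes the proof. \qed

\subsection{Proof of Proposition \ref{converse}}

Put $h=h(\lambda)=h(\mu)>0$ and fix a small $\eps>0$. Apply Lemma \ref{predict} with $p=|A|$. Given $n$, say that a multiple $k$ of $L$ with $k+L\le n$ is \emph{fine} if
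\[
\xi_k\in C_{x_k^{-1}x_{k+L}}\qquad\text{and}\qquad\sup_{u\in\Phi}d(\xi_k,x_k^{-1}x_nuA)<\rho .
\]
The first condition holds with asymptotic frequency greater than $1-\eps$. By (CC), the probability that the second one fails tends to $0$ as $n-k\to\infty$. So the event $\Omega_n$ that at least $(1-2\eps)n/L$ multiples are fine has probability tending to $1$.

For a fixed $g\in G$, the product
\[
W_g=\prod_{k}\psi_{x_k^{-1}gA}(x_k^{-1}x_{k+L}),
\]
taken over all multiples $k$ of $L$ with $k+L\le n$, has mean at most $1$. On $\Omega_n\cap\{g\in x_n\Phi\}$ it is at least $e^{h_\eps n}$, where $h_\eps=(1-2\eps)(h-2\eps)-\eps$. Thus this event has probability at most $e^{-h_\eps n}$. Averaging over $g$ with respect to $\mu^{*n}$ gives
\[
\EE\big[\one_{\Omega_n}\,\mu^{*n}(x_n\Phi)\big]\le e^{-h_\eps n}.
\]
So $\mu^{*n}(x_n\Phi)\le e^{-(h_\eps-\eps)n}$ with probability tending to $1$. Since $h_\eps\to h(\mu)$ as $\eps\to0$, Theorem \ref{KV} shows that $\Phi$ is $\mu$-thin. \qed

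\section{About $\R$-trees and the circle}\label{trees}

\subsection{The observers' topology and condition (CA)}

A \emph{direction} at a point $p$ of $\hT$ is a component of the complement of $p$. The point $p$ is a \emph{branch point} if there are at least three directions at $p$. The observers' topology is generated by the directions. It is compact and Hausdorff, and it induces the usual topology on arcs \cite{CHL}. For $\TT$ separable it has a countable base, and we fix a compatible metric.

The finite intersections of directions form a base of convex, hence connected, open sets with finite boundary. The arc $[p,p']$ consists of $p$, $p'$ and the points separating them. Hence homeomorphisms of $\hT$ preserve arcs and medians of triples.

\begin{lemma}\label{CAarc}
Every action by homeomorphisms on $\hT$ or on the circle satisfies {\rm(CA)}.
\end{lemma}

\begin{proof}
Cover the space by finitely many connected sets of diameter less than $r$, and let $A$ contain a point of each. Cover it also by finitely many open sets of diameter less than $\rho$ with finite boundary, and let $B$ be the union of their boundaries. A connected set which misses $B$ has diameter less than $\rho$.

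Given $z$ and $g$, take a member $J\ni z$ of the first cover. If $g^{-1}J$ meets $B$, then $d(z,gB)<r$. Otherwise $g^{-1}J$ has diameter less than $\rho$, and it contains $g^{-1}z$ and a point of $g^{-1}A$.
\end{proof}

\subsection{The limit point}

In the rest of this section, $\mu$ is non-degenerate. Every stationary measure is then quasi-invariant. The next lemma is classical for the circle \cite{DKN}, and for trees it is close to results of \cite{M,DM}. We include a proof.

\begin{lemma}\label{limit}
For an action of type $(T)$ or $(S)$, there is a unique stationary measure $\lambda$. It defines a non-trivial $\mu$-boundary, and $x_n\lambda\to\delta_\xi$ almost surely. Every direction in type $(T)$, and every open arc in type $(S)$, has positive measure.
\end{lemma}

\begin{proof}
Let $\lambda$ be any stationary measure. It has no atom, since the atoms of maximal mass would form a finite invariant set. In type $(S)$, its support is closed and invariant, so it is the whole circle. In type $(T)$, the intersection of the complements of the null directions is a closed invariant subtree containing the support, so there is no null direction.

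By Section \ref{bdy}, it remains to prove that $\lambda_\infty$ is a Dirac measure. Suppose not, for a path such that $x_ng\lambda\to\lambda_\infty$ for all $g\in G$.

In type $(S)$, take an arc $I$ whose endpoints are not atoms of $\lambda_\infty$, with $\tau=\lambda_\infty(I)\in(0,1)$. Along a subsequence, $x_n^{-1}I$ converges to a closed arc $J$, a priori possibly a point or the whole circle. As $\lambda$ has no atom, $\lambda(gJ)=\tau$ for all $g\in G$. So $J$ is a proper closed arc which does not have arbitrarily short images. This is a contradiction.

In type $(T)$, for $\theta<1$, let $Y_\theta$ be the set of points at which every direction has $\lambda$-measure at most $\theta$. This set is convex: if $p$ lies between $p_1$ and $p_2$, a direction at $p$ misses one of the $p_i$, so it is contained in a direction at that $p_i$. It is also closed. Indeed, a direction $D$ at $p$ is an increasing union of directions $D'$ whose closures miss $p$. If $\lambda(D)>\theta$, then $\lambda(D')>\theta$ for one of them, and the complement of $\overline{D'}$ is a neighbourhood of $p$ disjoint from $Y_\theta$.

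Choose a point $p$ which separates two points of the support of $\lambda_\infty$ and is not an atom of it. Some direction at $p$ has $\lambda_\infty$-measure $\tau\in(0,1)$. Fix $\theta$ with $\max(\tau,1-\tau)<\theta<1$. For each $g\in G$ we have $g^{-1}x_n^{-1}p\in Y_\theta$ for all large $n$. So the closed invariant subtree $Y=\bigcap_g gY_\theta$ contains the accumulation points of $x_n^{-1}p$, and it is not empty.

This subtree is not a single point. For each end point $q$ of $Y$, the complement of the direction at $q$ containing $Y\setminus\{q\}$ has measure at least $1-\theta$, and these complements are pairwise disjoint. The end points of $Y$ therefore form a finite non-empty invariant set. This is again a contradiction.
\end{proof}

\subsection{Neighbourhoods of the identity}

\begin{lemma}\label{nbhd}
For an action of type $(T)$ or $(S)$ the following hold.
\begin{enumerate}
\item Suppose that every open set $U$ of positive measure satisfies $f_nU\cap U\neq\emptyset$ for all large $n$. Then $f_n\to1$.
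\item Some neighbourhood of the identity satisfies {\rm(CC)}.
\end{enumerate}
\end{lemma}

\begin{proof}
In type $(T)$, let $b$ be a branch point; one exists, since $\hT$ is not an arc or a point. Let $D_1,D_2,D_3$ be distinct directions at $b$. Any triple with one point in each $D_i$ has median $b$. So an element $f$ with $fD_i\cap D_i\ne\emptyset$ for $i=1,2,3$ fixes $b$. This proves (1).

If $V$ is a convex open neighbourhood of $\xi$, then $x_n\lambda(V)\to1$. So the three sets $x_nD_i$ eventually meet $V$, and then $x_nb\in V$. Thus (CC) holds for the stabilizer of $b$, with $A=\{b\}$.

In type $(S)$, identify the circle with $\R/\Z$. Let $q\geq3$. If $fU\cap U\neq\emptyset$ for each of the $q$ arcs $U=(i/q,(i+1)/q)$, then $f$ preserves the orientation and moves every point by at most $2/q$. This proves (1).

For (2), let $A=\{0,1/3,2/3\}$, and let $\Phi$ consist of the elements moving every point by less than $1/10$. The arcs $J_a$ of radius $1/10$ about the points $a\in A$ are disjoint. Let $V$ be a short open arc containing $\xi$. For large $n$ the three arcs $x_nJ_a$ meet $V$, and at most two of them contain an endpoint of $V$. So $x_nJ_a\subset V$ for some $a$, and then $x_nua\in V$ for all $u\in\Phi$.
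\end{proof}

\section{About hyperbolic spaces and convergence groups}\label{hyp}

\subsection{Actions of type $(H)$}

Fix $o\in X$. Write $(\cdot|\cdot)$ for the Gromov product at $o$, and let $d$ be a visual metric on $\partial X$, comparable to $e^{-\kappa(\cdot|\cdot)}$ for some $\kappa>0$. The limit set $\Lambda$ is complete and separable, and $G$ acts minimally on it. The isometries which move $o$ by at most a given amount are uniformly Lipschitz on $\Lambda$.

Let $\mu$ be non-degenerate. By \cite[Theorem 1.1]{MT}, $x_no$ converges almost surely to a point $\xi\in\Lambda$, whose law $\lambda$ is non-atomic and is the unique stationary measure. By minimality, its support is $\Lambda$.

\begin{lemma}\label{hyplemma}
An action of type $(H)$ satisfies {\rm(CA)} and both conclusions of Lemma \ref{nbhd}.
\end{lemma}

\begin{proof}
Let $A=\{a_1,a_2\}$ consist of two distinct points of $\Lambda$. The constants below depend only on $X$, $o$, $d$ and $A$. For $g\in G$ and $z\in\Lambda$,
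\begin{equation}\label{gromov}
(z|go)+(g^{-1}z|g^{-1}o)=d_X(o,go)+O(1).
\end{equation}
By hyperbolicity, $(a_i|g^{-1}o)=O(1)$ for at least one $i$, and then $(ga_i|go)=d_X(o,go)+O(1)$. Using hyperbolicity again, $(z|ga_i)\ge(z|go)-O(1)$. Thus
\begin{equation}\label{attract}
d(z,gA)\le Ce^{-\kappa(z|go)}\qquad\text{for all }g\in G,\ z\in\Lambda .
\end{equation}

Let $K$, $r$ and $\rho$ be as in (CA). By \eqref{gromov} and \eqref{attract}, there is $M$ such that $d_X(o,go)\ge M$ implies $d(z,gA)<r$ or $d(g^{-1}z,g^{-1}A)<\rho$. The remaining elements $g$ are uniformly Lipschitz. So (CA) holds if $B$ is the union of $A$ and a sufficiently fine finite net in $K$.

Fix three distinct points of $\Lambda$. The points of $X$ from which an ideal triangle has all three Gromov products below a given bound form a set of uniformly bounded diameter. So there is $M'$ such that $d_X(o,fo)\le M'$ for every isometry $f$ which sends some triple close to ours to another triple close to ours.

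In particular, $\Phi=\{u: d_X(o,uo)\le M'\}$ is a neighbourhood of the identity. It satisfies (CC) by \eqref{attract}, because $(\xi|x_nuo)\to\infty$ uniformly in $u\in\Phi$.

Finally, let $f_n$ be as in Lemma \ref{nbhd}(1). Then $f_n\in\Phi$ for large $n$, so the $f_n$ are uniformly Lipschitz. For each $z\in\Lambda$ there are $z_n\to z$ with $f_nz_n\to z$. Hence $f_nz\to z$.
\end{proof}

If $f_n\to1$, then $g^{-1}f_ng\to1$ for each $g\in G$, so $f_n$ eventually moves $go$ by at most $M'$. It follows that the action is discrete as soon as, for every $M'$, only finitely many elements move all the points of some finite subset of $Go$ by at most $M'$. The existence of a WPD element gives this with two points. Likewise, proper actions on finite products are discrete.

\subsection{Proof of Corollary \ref{convergence}}

By definition of a convergence action, every sequence of distinct elements has a subsequence $f_n$ for which there are $\alpha,\beta\in Z$ such that $f_n\to\alpha$ locally uniformly off $\beta$. Then $f_n^{-1}\to\beta$ locally uniformly off $\alpha$.

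A stationary measure $\lambda$ has no atom, by the assumption on finite orbits. Almost every path visits infinitely many elements, so $x_n\lambda$ tends to a Dirac measure along a subsequence. By Section \ref{bdy}, $\lambda$ is unique and $(Z,\lambda)$ is a non-trivial $\mu$-boundary.

Let $\UU$ consist of three open sets of positive measure with disjoint closures. For any $\alpha,\beta$, one of these closures misses both points. Hence $\Phi(\UU)$ is finite.

To check (CA), let $A$ consist of two distinct points. We claim that for all but finitely many $g$, every $z$ satisfies $d(z,gA)<r$ or $d(g^{-1}z,g^{-1}A)<\rho$. Otherwise there are counterexamples $(f_n,z_n)$, with $f_n,\alpha,\beta$ as above. Since $d(\alpha,f_nA)\to0$, the points $z_n$ stay away from $\alpha$, so $f_n^{-1}z_n\to\beta$. But $d(\beta,f_n^{-1}A)\to0$, a contradiction. So (CA) holds if $B$ is the union of $A$ and the preimages of a finite $r/2$-net under the exceptional elements. Theorem \ref{criterion} applies. \qed

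\section{Proofs of the main theorems}\label{proofs}

Let $G$ act on $Z_1,\dots,Z_s$, each action being of type $(T)$, $(S)$ or $(H)$, and let $\mu$ be non-degenerate with finite entropy. By Sections \ref{trees} and \ref{hyp}, each $Z_t$ is a non-trivial $\mu$-boundary satisfying (CA).

Choose a countable base of each $Z_t$, and enumerate the members of these bases which have positive measure. Let $\UU_n$ consist of the first $n$ of them. By Lemmas \ref{nbhd}(1) and \ref{hyplemma},
\begin{equation}\label{base}
f_n\in\Phi(\UU_n)\ \text{ for all }n\quad\Longrightarrow\quad f_n\to1 .
\end{equation}

\begin{proof}[Proof of Theorems \ref{tree}, \ref{circle} and \ref{main}]
If all the sets $\Phi(\UU_n)$ were infinite, we could choose distinct elements $f_n\in\Phi(\UU_n)$, and by \eqref{base} the action would not be discrete. So one of them is finite, and Theorem \ref{criterion} gives Theorem \ref{main}. The actions in Theorems \ref{tree} and \ref{circle} are discrete, so these theorems follow.
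\end{proof}

\begin{proof}[Proof of Theorem \ref{iff}]
By \eqref{base}, every neighbourhood of the identity contains some $\Phi(\UU_n)$. If the neighbourhood is $\mu$-thin, so is $\Phi(\UU_n)$, and Theorem \ref{criterion} applies.

Conversely, by Lemmas \ref{nbhd}(2) and \ref{hyplemma}, each factor has a neighbourhood of the identity $\Phi_t$ which satisfies (CC) with some finite set $A_t$. The neighbourhood $\bigcap_t\Phi_t$ satisfies (CC) in $Z$ with the set $A_1\times\dots\times A_s$. If $(Z,\lambda)$ is maximal, this neighbourhood is $\mu$-thin by Proposition \ref{converse}.
\end{proof}

For a single tree, the neighbourhood used in this proof is the stabilizer of an arbitrary branch point. We have therefore proved the following statement, in which no assumption is made on stabilizers.

\begin{corollary}
Let $G$ have an action of type $(T)$ on $\hT$, let $b$ be a branch point, and let $\mu$ be non-degenerate with finite entropy. Then $\hT$ is the Poisson boundary of $(G,\mu)$ if and only if the stabilizer of $b$ is $\mu$-thin.
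\end{corollary}

\section{Examples}\label{examples}

In this section, all measures are non-degenerate with finite entropy.

\subsection{Extensions}

It was observed in \cite{GM} that the Poisson boundary of a free group survives in its cyclic extensions. In the present setting, the reason is that discreteness passes from a normal subgroup to the whole group.

\begin{lemma}\label{normal}
Let $G$ act as in Theorem \ref{iff}, and let $N$ be a finitely generated normal subgroup with finite centralizer. If the action of $N$ is discrete, then so is the action of $G$.
\end{lemma}

\begin{proof}
Let $f_n\to1$, and let $w$ be a generator of $N$. The elements $w^{-1}f_nwf_n^{-1}$ of $N$ tend to $1$; in type $(H)$, this uses that the $f_n^{\pm1}$ are uniformly Lipschitz. So they take only finitely many values. Hence the $f_n$ lie in finitely many cosets of the centralizer of $N$, and they cannot all be distinct.
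\end{proof}

Let $F$ be a free group of finite rank at least $2$, and let $\alpha$ be an automorphism of infinite order in $\mathrm{Out}(F)$. By \cite{GJLL}, the group $F\rtimes_\alpha\Z$ acts by homotheties on an $\R$-tree $\TT$ on which $F$ acts isometrically, non-trivially, minimally and with trivial arc stabilizers. By Lemma \ref{normal}, $\hT$ is the Poisson boundary of $F\rtimes_\alpha\Z$. There is no need to distinguish polynomial from exponential growth, or to pass to a quotient of $\hT$.

Similarly, let $G$ contain the fundamental group of a closed hyperbolic surface $S$ as a normal subgroup with finite centralizer. Then $G$ acts on the circle $\partial\pi_1(S)$, and this circle is its Poisson boundary. This includes the mapping tori of automorphisms with linear growth, the case left untreated in \cite{GM}.

The condition on the centralizer matters. If $F$ and $F'$ are non-abelian free groups, Theorem \ref{main} identifies the Poisson boundary of $F\times F'$ with $\partial F\times\partial F'$. The centralizer of $F$ acts non-trivially on this space and trivially on $\partial F$, so $\partial F$ alone is not maximal. Thus the statement on direct products in Theorem 3 of the arXiv version of \cite{GM} requires $F'$ to be cyclic.

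\subsection{A group which is not acylindrically hyperbolic}\label{exotic}

We finally show that Theorem \ref{tree} goes beyond the groups of \cite{CFFT}, even for isometric actions on simplicial trees. Call an action of a countable group on a countable simplicial tree \emph{admissible} if
\begin{itemize}
\item it has two loxodromic elements with no common fixed end, and the tree is a union of axes;
\item every vertex has valence at least $3$;
\item only the identity fixes three distinct edges with a common vertex.
\end{itemize}
Inversions are allowed. An admissible action satisfies the hypotheses of Theorem \ref{tree}.

\begin{proposition}
Some group which is not acylindrically hyperbolic has an admissible action.
\end{proposition}

\begin{proof}
Start with an admissible action of $G$ on $T$, and a loxodromic element $g$ with axis $\mathcal A$. Let $D$ be the infinite dihedral group acting on $\mathcal A$, generated by $g$ and the reflection in a vertex. Put $G'=G*_{\langle g\rangle}D$, and let $\mathcal S$ be its Bass--Serre tree. Gluing copies of $T$ and of $\mathcal A$ along copies of $\mathcal A$, according to the pattern of $\mathcal S$, gives a tree $T'\supset T$ on which $G'$ acts. The first two conditions of admissibility are clear.

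Suppose that $f\in G'$ fixes distinct edges $e_1,e_2,e_3$ with a common vertex. The vertices of $\mathcal S$ whose copy contains $e_i$ span an $f$-invariant subtree $\mathcal S_i$. If two of these subtrees are disjoint, then $f$ fixes the bridge between them. So $f$ is conjugate to a power of $g$, and it is trivial because it fixes a vertex of $T'$. Otherwise the three subtrees have a non-empty intersection. No copy of $\mathcal A$ contains the three edges, so this intersection is a single vertex, corresponding to a copy of $T$. Then $f$ lies in a conjugate of $G$, and it is trivial by admissibility of $T$.

So the action of $G'$ is admissible, and $g$ is conjugate to $g^{-1}$ in $G'$. Start from a free group of rank $2$ acting on its Cayley tree, and repeat this step countably many times, so that each loxodromic element is treated at some stage. In the limit we get an admissible action in which every loxodromic element is conjugate to its inverse.

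Homogeneous quasimorphisms of the limit group therefore vanish on loxodromic elements. In a non-elementary action, every element is a product of two loxodromic ones. So all homogeneous quasimorphisms are bounded, hence zero. An acylindrically hyperbolic group always has a non-zero one \cite{BF,O}.
\end{proof}

\end{document}
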